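\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\title{A square-root improvement of the Pach--Sharir exponent\\ for $k$-intersecting monotone curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Consider $n$ points and $n$ $x$-monotone curves in the plane, where any two of the curves have at most $k$ points in common. The 1998 theorem of Pach and Sharir bounds the number of incidences by $O_k(n^{3/2-1/(4k+2)})$. We prove the bound
\[
O_k\!\left(n^{\frac32-\frac{c}{\sqrt k\,\log^5 k}}\right),
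\]
where $c>0$ is an absolute constant. Thus the saving over the trivial exponent $3/2$ is at least $k^{-1/2-o(1)}$, rather than of order $1/k$. The point set is arbitrary, the curves need not be algebraic, and no configuration is forbidden. The same bound holds for $k$-intersecting convex curves.
\end{abstract}

\section{Introduction}

For a finite set $P$ of points and a finite family $\mathcal C$ of curves in the plane, we write
\[
I(P,\mathcal C)=\bigl|\{(p,\gamma)\in P\times\mathcal C: p\in\gamma\}\bigr|
\]
for the number of \emph{incidences}. Szemer\'edi and Trotter~\cite{ST} showed that $m$ points and $n$ lines have $O(m^{2/3}n^{2/3}+m+n)$ incidences, which is best possible. Sz\'ekely's proof~\cite{Sz} of this bound uses only that two lines meet at most once.

A family of curves is \emph{$k$-intersecting} if any two of its members have at most $k$ common points. For $n$ points and $n$ such curves, the Cauchy--Schwarz inequality gives $O_k(n^{3/2})$ incidences. Pach and Sharir proved the following stronger bound.

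\begin{theorem}[Pach--Sharir, \cite{PS}]\label{thm:PS}
For any set $P$ of $m$ points and any $k$-intersecting family $\mathcal C$ of $n$ simple curves,
\[
I(P,\mathcal C)=O_k\!\left(m^{\frac{k+1}{2k+1}}n^{\frac{2k}{2k+1}}+m+n\right).
\]
\end{theorem}

When $m=n$, the exponent is $\frac32-\frac1{4k+2}$. Finding the correct exponent for $k\ge2$ is a long-standing problem, recently emphasized by Suk and Zhou~\cite{SZ1,SZ2}. The best lower bound in the literature is still $\Omega(n^{4/3})$.

Improvements of Theorem~\ref{thm:PS} have required extra hypotheses. One approach cuts the curves into pseudo-segments. It works for pseudo-parabolas and pseudo-circles~\cite{TT,ANP,JJMT}, and for algebraic curves of bounded degree, where Sharir and Zahl~\cite{ShZ} obtained an exponent below $7/5$. For circles, Chan and Zheng~\cite{CZ} recently reached $61/45+\eps$. This approach breaks down for general families with $k\ge3$: if each crossing of an arrangement of lines is replaced by three nearby crossings, then quadratically many cuts are needed. Ezra and Sharir~\cite{ES} obtained better bounds for convex curves when $P$ is a grid. Finally, extending a theorem of Solymosi~\cite{So}, Suk and Zhou~\cite{SZ1} gained a factor $o(1)$ in Theorem~\ref{thm:PS} when a complete local incidence pattern is forbidden, and asked whether a polynomial factor can be gained.

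A curve is \emph{$x$-monotone} if it is the graph of a continuous function on an interval. Our main result shows that for such curves the Pach--Sharir exponent has the wrong dependence on $k$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that for every $k\ge2$, every set $P$ of $n$ points, and every $k$-intersecting family $\mathcal C$ of $n$ $x$-monotone curves,
\[
I(P,\mathcal C)=O_k\!\left(n^{\frac32-\frac{c}{\sqrt k\,\log^5k}}\right).
\]
\end{theorem}

\noindent
This is the case $m=n$ of the following theorem.

\begin{theorem}\label{thm:general}
There is an absolute constant $c'>0$ such that the following holds for every $k\ge2$, with $\eps=c'/(\sqrt k\log^5k)$. For any set $P$ of $m$ points and any $k$-intersecting family $\mathcal C$ of $n$ $x$-monotone curves,
\[
I(P,\mathcal C)=O_k\!\left(m^{\frac{1+\eps}{2+\eps}}n^{\frac2{2+\eps}}+m^{\frac1{2+\eps}}n+m\right).
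\]
\end{theorem}

For $m\ge n$, this is the bound of Theorem~\ref{thm:PS} with $k$ replaced by $O(\sqrt k\log^5k)$. After a generic rotation, a convex curve splits into at most three $x$-monotone arcs, so we also obtain the following.

\begin{corollary}
Theorems~\ref{thm:main} and~\ref{thm:general} hold for $k$-intersecting families of convex curves, and for $k$-intersecting families of simple curves that each consist of $O_k(1)$ $x$-monotone arcs.
\end{corollary}

For these curves and all large $k$, it follows that Theorem~\ref{thm:PS} is not tight, and that the question of Suk and Zhou has a positive answer even when nothing is forbidden. Our results have two limitations. They do not cover arbitrary simple curves, and the constant $c$ is small, so they improve on Theorem~\ref{thm:PS} only when $k$ is large.

The proof of Theorem~\ref{thm:PS} allows the curves to have $k$ degrees of freedom at every scale. We show that only about $\sqrt k$ degrees of freedom can persist over many scales. Take a bundle of nearby curves, and reveal the position of a random member near $l$ different places. Around each place, consider $l$ dyadic scales. Two curves that agree with the revealed data have only $k$ crossings to spread over $l^2$ pairs of a place and a scale. If $l^2\gg k$, they do not cross at a typical pair. The bundle is then almost linearly ordered there, which makes it cheap to describe. The revealed positions carry a lot of information, so we use the same positions for many resolutions and share their cost.

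As in~\cite{SZ1}, planarity enters through a separator theorem. Our use of levels to cut the plane follows Matou\v sek~\cite{Mat90}. Conditioning on random samples and telescoping the resulting mutual information is in the spirit of correlation rounding~\cite{RT}, and averaging entropy over scales is familiar from fractal geometry~\cite{HS}.

Section~\ref{sec:decode} contains the key lemma, which carries out the argument with $l$ places. Section~\ref{sec:tower} cuts the curves into pieces at many scales, and Section~\ref{sec:entropy} bounds the entropy of these pieces. We prove Theorem~\ref{thm:general} in Section~\ref{sec:proof}, and end with some open problems. All logarithms are in base $2$.

\section{A decoding lemma}\label{sec:decode}

We work in a combinatorial model. A \emph{$k$-system} consists of a set of $n$ \emph{curves}, a sequence of \emph{columns} $1,\dots,m$, a linear order $<_x$ on the curves for each column $x$, and an incidence relation between curves and columns. Two curves \emph{swap} at $(x,x+1)$ if $<_x$ and $<_{x+1}$ order them differently. We require that
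\begin{itemize}
\item any two curves swap at most $k$ times, and are incident with at most $k$ common columns;
\item the curves incident with a column $x$ form an interval of $<_x$.
\end{itemize}
Restricting to some of the curves and some of the columns, with all incidences between them, gives another $k$-system, called a \emph{subsystem}.

An \emph{arc} is a curve together with an interval of columns. Two arcs of one curve are \emph{disjoint} if their intervals are. A swap at $(x,x+1)$ \emph{lies in} an arc if both columns belong to its interval. Two arcs \emph{cross} if some swap of their curves lies in both.

We will use the following consequence of the Lipton--Tarjan separator theorem.

\begin{theorem}[Fox--Pach, \cite{FP}]\label{thm:FP}
From any $Q\ge2$ plane curves in general position with $X$ crossing points, one can delete $O(\sqrt X)$ curves so that each component of the intersection graph of the remaining curves has at most $2Q/3$ vertices.
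\end{theorem}

\begin{lemma}\label{lem:color}
There is an absolute constant $C_0\ge1$ with the following property. Let $\pi,\eta>0$, and let $\alpha$ be a random arc with rational probabilities, whose possible values on any one curve are pairwise disjoint. Suppose that for two independent copies of $\alpha$, the expected number of swaps of their curves that lie in both is at most $\pi$. Then there is a random color $\chi$, coupled with $\alpha$, such that
\begin{enumerate}
\item a special color $*$ has probability at most $\eta$, and every other color has probability at most $C_0\pi/\eta^2$;
\item if two arcs cross, then any colors other than $*$ that they can receive are equal.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho=C_0\pi/\eta^2$, and represent $\alpha$ by a multiset of $Q\ge2/\rho$ arcs. Draw these arcs as a wiring diagram in general position, with copies of the same arc running in parallel. There are at most $\pi Q^2$ crossing points. Apply Theorem~\ref{thm:FP} repeatedly to each component with more than $\rho Q$ arcs.

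For $i\ge0$, the components that get split and have size in $((3/2)^i\rho Q,(3/2)^{i+1}\rho Q]$ are pairwise disjoint, so there are at most $(2/3)^i/\rho$ of them. By Cauchy--Schwarz, they lose $O(Q\sqrt{(2/3)^i\pi/\rho})$ arcs in total. Summing over $i$, at most $\eta Q$ arcs are deleted if $C_0$ is large. Give the deleted arcs the color $*$, give each final component its own color, and draw a uniform member of the multiset.
\end{proof}

From now on $k$ is sufficiently large, and $O(\cdot)$ hides only absolute constants. We fix
\[
K=k^{10},\qquad J=k,\qquad G=10^6\lceil\log k\rceil,\qquad j=10G,\qquad \eta=\frac1{100(j+2)^2}.
\]
Let $l=2^\ell$ be the least power of two with $l^2\ge192C_0k\eta^{-4}$, and put
\[
L=2jl=\Theta(\sqrt k\log^5k),\qquad r=2^L.
\]

We next define a random set of positions. Let $N=2^\Lambda$ with $\Lambda\ge\ell+jl$, and identify the positions $1,\dots,N$ with $\{0,1\}^\Lambda$ in lexicographic order. An \emph{$i$-block} is the set of strings with a given prefix of length $i$. In each of the $l$ different $\ell$-blocks, independently, make the following choices. Choose $u_1$ uniformly. For $a=1,\dots,j$, choose an integer $i_a$ uniformly with
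\[
\ell+(a-1)l\le i_a<\ell+al,
\]
and then choose $u_{a+1}$ uniformly among the strings that first differ from $u_a$ in bit $i_a+1$. The positions $u_1,\dots,u_j$ from all the $\ell$-blocks are the $jl$ \emph{probes}. Finally, pick one $\ell$-block uniformly, and call its position $u_{j+1}$ the \emph{target}. We write $\omega$ for all these choices. The target is uniformly distributed.

\begin{lemma}\label{lem:decode}
Let $\mathcal F$ be a set of curves in a $k$-system. Suppose that each of them has $N$ pairwise disjoint arcs, numbered from left to right, and that each of these arcs has a label. Suppose also that some set $\cV$ of at most $2^{4G}N^2$ labels contains the labels of at least $(1-\eta)N$ arcs of every curve.

Let $f\in\mathcal F$ be random, with rational probabilities, and independent of $\omega$. Then there is a deterministic rule that takes $\omega$ and the labels of the arcs of $f$ at the probes and at the target, and outputs at most $j+1$ labeled arcs, with the following property. With probability at least $1/7$, one of the output arcs has the same label as the target arc of $f$ and does not cross it.
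\end{lemma}

\begin{proof}
Let $u_1,\dots,u_{j+1}$ and $i_1,\dots,i_j$ now denote the choices made in the $\ell$-block of the target. Put $i_0=\ell-1$ and $i_{j+1}=\Lambda$. For $0\le a\le j$, let $B_a$ be the $(i_a+1)$-block containing $u_{a+1}$. Let $\cD_a$ consist of the name of the chosen $\ell$-block, the numbers $i_1,\dots,i_j$, and the positions and labels of the first $a$ probes in \emph{every} $\ell$-block. Then $\cD_a$ determines $B_a$, and
\begin{equation}\label{eq:uniform}
\text{given $\cD_a$ and $f$, each of $u_{a+1},\dots,u_{j+1}$ is uniform in $B_a$.}
\end{equation}
Let $V$ be the label of the target arc, and let $\cD_{j+1}=(\cD_j,V)$. Define
\[
P_a(v)=\Pr[V=v\mid\cD_a],\qquad \iota_a=-\log P_a(V),
\]
so that $\iota_{j+1}=0$.

For $a\le j$, the \emph{$a$-fiber} of a label $v$ is the conditional distribution of the target arc given $\cD_a$ and $V=v$. An arc is \emph{$a$-free} if it crosses a random arc from the $a$-fiber of its label with probability at most $1/2$. Let $p$ be the probability that the target arc is $a$-free for some $a\in\{0,\dots,j\}$.

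It suffices to show that $p\ge0.3$. Indeed, the rule that outputs, for each $a$, a random arc from the $a$-fiber of $V$ then succeeds with probability at least $p/2>1/7$. Its random choices can be fixed without lowering this probability.

For a block $B$, let $f[B]$ be the smallest arc of $f$ containing its arcs at the positions in $B$. Draw $g$ and $g'$ independently from the distribution of $f$ given $\cD_a$. Let $\kappa_a$ be the expected number of their swaps that lie in both $g[B_a]$ and $g'[B_a]$. Clearly $\kappa_0\le k$.

For $a\ge1$, the distribution of $f$ given $\cD_a$ depends only on the positions and labels of the first $a$ probes in each $\ell$-block. Given these, $B_a$ is uniform among $l^2$ pairwise disjoint blocks, one for each choice of the $\ell$-block and of $i_a$. Two curves swap at most $k$ times, so
\[
\E\,\kappa_a\le k/l^2\qquad(1\le a\le j).
\]
Put $\bar\kappa_0=k$ and $\bar\kappa_a=k/(\eta l^2)$ for $a\ge1$. Then $\Pr[\kappa_a>\bar\kappa_a]\le\eta$.

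\begin{claim}\label{cl:step}
Let $0\le a<a'\le j+1$, and condition on a value of $\cD_a$ with $\kappa_a\le\bar\kappa_a$. Outside an event of probability $10\eta$, the following holds. If neither the target arc nor the arc of $f$ at $u_{a'}$ is $a$-free, then
\[
\iota_a-\iota_{a'}\ge2(i_{a'}-i_a-1)+\log\frac{\eta^3}{12C_0\bar\kappa_a}.
\]
\end{claim}

\begin{proof}
The positions $u_{a'}$ and $u_{j+1}$ lie in a common $i_{a'}$-block $B$. By \eqref{eq:uniform}, $B$ is independent of $f$ and uniform among the $2^{i_{a'}-i_a-1}$ such blocks in $B_a$. So Lemma~\ref{lem:color} applies to $\alpha=f[B]$ with $\pi=\bar\kappa_a4^{-(i_{a'}-i_a-1)}$. Draw $\chi$ given $\alpha$, independently of everything else, and put $\rho=C_0\pi/\eta^2$. Let $V'$ be the label of the arc at $u_{a'}$. By \eqref{eq:uniform}, this arc and the target arc have the same joint distribution with $\chi$.

Call a label $v$ \emph{spoiled} if $\Pr[\chi=*\mid V=v]>1/4$. Say that $v$ \emph{favors} a color $z\ne*$ if $\Pr[\chi=z\mid V=v]>1/4$. Outside an event of probability $\eta+4\eta+4\eta$, we have $\chi\ne*$ and neither $V$ nor $V'$ is spoiled.

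Suppose this is the case and the target arc is not $a$-free. It crosses more than half of its fiber. Whenever it crosses an arc of the fiber, the two larger arcs over their $i_{a'}$-blocks cross as well, so the other one is colored $\chi$ or $*$. Hence $V$ favors $\chi$. The same argument applies to $V'$. Thus, if neither arc is $a$-free, then $V$ and $V'$ are \emph{linked}, meaning that they favor a common color.

A label favors at most three colors. The labels favoring a given color $z$ have total probability at most $4\Pr[\chi=z]\le4\rho$. So the labels linked to any fixed label have total $P_a$-measure at most $12\rho$. Since $\cD_{a'}$ determines $\cD_a$ and $V'$, we get
\[
\Pr\Bigl[V\text{ is linked to }V'\text{ and }P_{a'}(V)<\frac{\eta}{12\rho}P_a(V)\Bigm|\cD_{a'}\Bigr]\le\frac{\eta}{12\rho}\cdot12\rho=\eta.
\]
Outside this event too, $\iota_a-\iota_{a'}\ge\log(\eta/(12\rho))$, which is the stated bound.
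\end{proof}

The hypothesis on $\cV$ shows that, with probability at least $1-2\eta$,
\begin{equation}\label{eq:iota0}
\iota_0\le\log(|\cV|/\eta)\le2\Lambda+4G+\log(1/\eta).
\end{equation}
By the union bound, with probability at least $1-(j+2)\eta-5(j+2)^2\eta\ge0.9$, we have \eqref{eq:iota0}, all the inequalities $\kappa_a\le\bar\kappa_a$, and the conclusion of Claim~\ref{cl:step} for all pairs $a<a'$. Call such an outcome \emph{typical}.

Call $a'\in\{1,\dots,j\}$ \emph{bad} if the arc of $f$ at $u_{a'}$ is $a$-free for some $a<a'$. Applying \eqref{eq:uniform} with $\cD_{a'-1}$, we see that $a'$ is bad with probability at most $p$. So with probability at least $1-p-2p$, the target arc is not $a$-free for any $a$, and at least $j/2$ indices are not bad.

Such an outcome cannot be typical. To see this, let $a_1<\dots<a_w$ be the indices that are not bad, and apply Claim~\ref{cl:step} to consecutive terms of $0,a_1,\dots,a_w,j+1$. By the choice of $l$, every step but the first gives $\iota_a-\iota_{a'}\ge2(i_{a'}-i_a)+2$. Adding up the steps,
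\[
\iota_0\ge2(\Lambda-\ell)+2w-\log(12C_0k\eta^{-3})\ge2\Lambda+9G+\log(1/\eta),
\]
contrary to \eqref{eq:iota0}. Therefore $1-3p\le0.1$, and $p\ge0.3$.
\end{proof}

\section{A tower of windows}\label{sec:tower}

For a $k$-system with $m$ columns, $n$ curves and $I$ incidences, put
\[
s=I/n,\qquad d=I/m,\qquad \Phi=m/s^2.
\]
Counting pairs of curves incident with a common column gives $md(d-1)\le kn^2$. Hence
\begin{equation}\label{eq:CS}
\Phi\ge\frac1{2k}\qquad\text{whenever }d\ge2.
\end{equation}
Our goal is to find a subsystem in which $\Phi$ is much smaller, while $s$ and $d$ have not dropped too far. Throughout, $M$ is a constant that is sufficiently large in terms of $k$. If $s,d\ge M$, then also $n\ge M$ and $m\ge s^2/(2k)$.

\begin{lemma}\label{lem:tower}
Suppose that $s,d\ge M$, and that at least $I/2$ incidences lie on curves with at most $4s$ incidences. Then there are integers $0\le e_t\le JG$ and powers of two $N_t\le Kr$, for $1\le t\le J$, a rooted tree of \emph{windows} with levels $0,\dots,J$, and a set of \emph{pieces}, with the following properties. Here $R_t=2^{e_t}r^2$ and $m_t=m_0/(R_1\cdots R_t)$, where $m_0$ is the power of two in $[m,2m)$.
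\begin{enumerate}
\item[(a)] A window $W$ of level $t$ has a set $P_W$ of at most $m_t$ columns, contained in that of its parent. The \emph{span} of $W$ is the smallest interval containing $P_W$. A window of level $t-1$ has at most $5R_t$ children.
\item[(b)] A piece of level $t$ is a pair $(f,W)$, where $W$ has level $t$, viewed as the arc of $f$ over the span of $W$. Each piece $(f,W)$ of level $t-1$ has exactly $N_t$ \emph{children}, that is, pieces $(f,W')$ with $W'$ a child of $W$. Every piece of level $t$ is such a child.
\item[(c)] There are numbers $s_t$ with $sK^{-3J}/(N_1\cdots N_t)\le s_t\le4s$ such that, for each piece $(f,W)$ of level $t$, the curve $f$ is incident with at least $s_t$ columns of $P_W$. There are at least $IK^{-3J}/s_t$ pieces of level $t$.
\item[(d)] Each window other than the root has a \emph{gate}, which is an interval of $<_x$ for some $x$ in its span. If $(f,W)$ is a piece of level $t-1$, then $f$ lies in the gates of at most $KR_t/r$ children of $W$. If $e_t<JG$, then the children of $(f,W)$ are pairwise disjoint arcs, and $f$ lies in the gates of their windows.
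\end{enumerate}
\end{lemma}

\begin{proof}
We first build the windows from the root down. At each level, the surviving incidences are distributed among the windows, and those assigned to $W$ have their columns in $P_W$. The root receives all columns and all incidences on curves with at most $4s$ incidences. Each level will keep at least a $1/K$ fraction of the incidences.

Suppose level $t-1$ has been built. Discard the windows with fewer than $4sr$ incidences. The number of windows is bounded in terms of $k$, and $I=sn\ge sM$, so this loses at most half of the incidences.

Consider a remaining window $W$. Let $w(f)$ be the fraction of its incidences that lie on $f$, so $w(f)\le1/r$. Below we consider only curves of positive weight. Let $y_x(f)$ be the total weight of the curves below $f$ in $<_x$. Then
\[
\sum_x|y_{x+1}(f)-y_x(f)|\le k.
\]
For $\theta\in[0,1)$, say that $f$ is in \emph{band} $\lfloor ry_x(f)+\theta\rfloor$ at column $x$. For uniform $\theta$, each curve changes band at most $kr$ times in expectation. Fix $\theta$ so that the weighted average number of band changes is at most $kr$. At each column, every band consists of consecutive curves of total weight at most $2/r$.

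For each band, list in order the columns $x$ at which some incidence $(f,x)$ of $W$ has $f$ in that band. If the curves incident with $x$ have total weight $w_x$, then $x$ appears in at most $2+rw_x$ lists, because these curves are consecutive. Since $\sum_xw_x\le4s$, the total length of the lists is at most $2m_{t-1}+4sr\le3m_{t-1}$.

For $0\le e\le JG$, cut each list into consecutive \emph{groups of depth $e$}, each with $m_{t-1}/(2^er^2)$ columns except possibly the last. There are at most $3\cdot2^er^2+r+1\le5\cdot2^er^2$ such groups. Each group of depth $e-1$ splits into at most two groups of depth $e$. The gate of a group is the smallest interval containing the curves that are in its band at its first column. On weighted average, a curve lies in at most $10\cdot2^er$ gates of depth $e$.

Discard the curves with more than $Kr/4$ band changes, and those that lie in more than $K2^er$ gates of depth $e$ for some $e$. By Markov's inequality, their total weight is less than $1/2$.

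Consider a remaining incidence $(f,x)$. For each $e$, its column belongs to one group of depth $e$ in the band of $f$ at $x$. Assign the incidence to the first of these groups over whose span $f$ stays in that band, or to the group of depth $JG$ if there is none.

The incidences of a curve $f$ are assigned to at most $Kr$ groups of any given depth $e$. For $e=0$, this holds because $f$ lies in their gates. For $e\ge1$, the curve enters or leaves the band within the span of the parent group. Each band change accounts for at most two parent groups, and hence for at most four groups of depth $e$.

Let $e_t$ be the depth receiving the most incidences, counted over all windows of level $t-1$, and keep only those incidences. The groups of depth $e_t$ are the windows of level $t$. We have kept a fraction of at least $1/(4(JG+1))\ge1/K$. Let the pieces be the pairs $(f,W)$ such that $f$ has an incidence in $W$. Now (a) and (d) hold. For the disjointness in (d), note that groups of one band and one depth have disjoint spans, and that a curve cannot be in two bands at the same column.

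It remains to delete pieces so that (b) and (c) hold. At least $I/(2K^J)$ incidences reach level $J$, and each curve has at most $(Kr)^J$ pieces there. Those pieces with fewer than $s/(4K^J(Kr)^J)$ incidences carry at most half of them, and we delete these. The sizes of the others fall into at most $K$ dyadic ranges. Keep the range $[s^*,2s^*)$ carrying the most incidences.

Next, for $t=J,\dots,1$, sort the pieces of level $t-1$ by the dyadic range $[N_t,2N_t)$ containing their number of surviving children. Keep the range with the most children, and trim each piece in it to exactly $N_t$ children. Deleting a piece also deletes its descendants. Each round keeps at least a $1/K$ fraction of the pieces of level $J$. If $n^*\le n$ curves survive, then
\[
n^*s^*N_1\cdots N_J\ge\frac{I}{8K^{2J+1}}\ge IK^{-3J}.
\]
So (c) holds with $s_t=s^*N_{t+1}\cdots N_J$.
\end{proof}

We measure the inefficiency of level $t$ by the number $D_t$ defined by
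\[
2^{D_t}=K^2R_t/N_t^2.
\]
Since $N_t\le Kr$, we have
\begin{equation}\label{eq:D}
D_t\ge e_t\ge0,\qquad R_t\le2^{D_t}r^2,\qquad N_t\ge2^{-D_t/2}r,\qquad KR_t/r\le2^{D_t}N_t.
\end{equation}

\section{Short pieces have small entropy}\label{sec:entropy}

In this section we fix a tower as in Lemma~\ref{lem:tower}, and assume that
\begin{equation}\label{eq:efficient}
D_1+\dots+D_J<JG/2000.
\end{equation}
In particular, $e_t<JG$ for all $t$. Put $\sigma_t=\lceil5D_t+5\log K\rceil$. Then $\sum_t\sigma_t\le JG/200$, and $\sigma_t\le6G$ whenever $D_t\le G$.

A \emph{cut} is a pair $(x,U)$, where $U$ is an upper segment of $<_x$. Let $A_f$ be the set of cuts with $f\in U$. Every interval of $<_x$ is the difference of two upper segments, which give its two \emph{bounding cuts}.

We define a probability measure $\mu_W$ on the cuts in the span of each window $W$, starting from the leaves. If $W$ has level $t$, then $\mu_W$ is the sum of
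\begin{itemize}
\item mass $1/(6m_t)$ on each bounding cut of the set of curves incident with $x$, for each $x\in P_W$;
\item mass $1/(30R_{t+1})$ on each bounding cut of the gate of each child of $W$;
\item the measures $\mu_{W'}/(15R_{t+1})$, over the children $W'$ of $W$.
\end{itemize}
Each part has total mass at most $1/3$, and the remaining mass is placed on a cut with $U=\emptyset$. Let $\delta_W(f,g)=\mu_W(A_f\triangle A_g)$. If $W$ has level $t-1$, then
\begin{equation}\label{eq:children}
\sum_{W'\text{ child of }W}\delta_{W'}(f,g)\le15R_t\,\delta_W(f,g).
\end{equation}
If two pieces $(f,W)$ and $(g,W)$ do not cross, then $A_f$ and $A_g$ are nested on the support of $\mu_W$, so
\begin{equation}\label{eq:nested}
\delta_W(f,g)=|\mu_W(A_f)-\mu_W(A_g)|.
\end{equation}

The sets $A_f$ have VC-dimension at most $k+1$. Indeed, the cuts of a shattered set lie in distinct columns, and two curves realizing the two alternating patterns swap between any two consecutive ones. The symmetric differences $A_f\triangle A_g$ therefore have VC-dimension $O(k)$.

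For each window $W$, independently, draw a sequence of independent cuts from $\mu_W$, called the \emph{sample} of $W$. The \emph{pattern} $X_W^b(f)$ records which of the first $2^b$ cuts belong to $A_f$. By the Sauer--Shelah lemma, for a fixed sample it takes at most $2^{(k+1)(b+1)}$ values. Call the sample \emph{good} if
\[
X_W^b(f)=X_W^b(g)\ \Longrightarrow\ \delta_W(f,g)\le K2^{-b}\qquad\text{for all }f,g\text{ and all }0\le b\le k^2.
\]
The net theorem (see~\cite{HW,Mat02}) states that, in VC-dimension $v$, a sample of size $O(\alpha^{-1}(v\log(2/\alpha)+\log(1/\beta)))$ meets every set of measure more than $\alpha$ with probability at least $1-\beta$. Taking $\alpha=K2^{-b}$ and $\beta=K^{-2}$ for each $b$, we see that the sample is good with probability at least $1-1/K$.

For a uniformly random piece $(f,W)$ of level $t$, define the Shannon entropies
\[
h_t(b)=H\bigl(X_W^b(f)\bigm|W,\text{ all samples}\bigr),\qquad \bar h_t(b)=\frac1L\sum_{q=b}^{b+L-1}h_t(q).
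\]
The function $h_t$ is nondecreasing, and $h_t(b)\le(k+1)(b+1)$. We will show that at a deep level and a resolution $b$ of order $JG$, the entropy is only $O(Lb)$.

For the next three lemmas, fix a window $W$ of level $t-1$ and a good sample for it, and drop the subscript $t$ from $R,N,D,\sigma$. Let $f$ be uniform among the curves that form a piece with $W$, and write $X^b=X^b_W(f)$. A \emph{$b$-class} is the set of these curves with a given value of $X^b$. Let $(f,W')$ be a uniformly random child of $(f,W)$, and put
\[
Y^q=\bigl(W',X^q_{W'}(f)\bigr).
\]
All entropies in these lemmas are conditional on the samples of the children of $W$.

The \emph{$q$-label} of a piece $(g,W')$ is the pair $(W',\lfloor K2^q\mu_{W'}(A_g)\rfloor)$. It determines the $q'$-label for every $q'\le q$. By \eqref{eq:nested},
\begin{equation}\label{eq:close}
\text{two noncrossing pieces with the same $q$-label satisfy }\delta_{W'}\le2^{-q}/K.
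\end{equation}
Two pieces this close have the same value of $Y^q$ with probability at least $1-1/K$ over the sample of $W'$.

\begin{lemma}\label{lem:labels}
Let $3L+D\le b\le k^2$ and $q\le b+2L$, and fix a $b$-class. The children of its pieces have $2^{O(L+D)}$ distinct $q$-labels. Moreover, there is a set $\cV$ with
\[
|\cV|\le30K\,4^D2^{q-b}N^2+2^{D+1}N
\]
that contains the $q$-labels of at least $(1-1/K)N$ children of every piece in the class.
\end{lemma}

\begin{proof}
Fix a member $g_0$ of the class. For every member $g$, \eqref{eq:children} gives
\[
\sum_{W'}|\mu_{W'}(A_g)-\mu_{W'}(A_{g_0})|\le15RK2^{-b}.
\]
There are at most $5R$ windows $W'$, and $R\le2^{2L+D}$, so the first assertion follows.

Next, $\delta_W(g,g_0)\le K2^{-b}<1/(30R)$, so $g$ and $g_0$ lie in the same gates of children of $W$. By Lemma~\ref{lem:tower}(d) and \eqref{eq:D}, the children of all pieces in the class together use at most $2^DN$ windows. For all but $N/K$ children of $(g,W)$, the corresponding term of the sum above is at most $15RK^22^{-b}/N$. In each window, this leaves at most
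\[
30RK^32^{q-b}/N+2=30K2^D2^{q-b}N+2
\]
possible labels.
\end{proof}

Our first estimate says that passing to a child loses at most $\sigma$ in resolution.

\begin{lemma}\label{lem:base}
Let $q\ge4L$ and $q+\sigma\le k^2$.
\begin{enumerate}
\item[(i)] Suppose $D\le L/2$, and fix a $(q+\sigma)$-class. Take a uniformly random child of a piece in the class, and then a uniformly random such child with the same $q$-label. These two pieces cross with probability at most $3/K$.
\item[(ii)] For every value of $D$, we have $H(Y^q\mid X^{q+\sigma})=O(L+D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply Lemma~\ref{lem:labels} with $b=q+\sigma$. By the choice of $\sigma$, and since $N2^{-D}\ge r^{1/4}$, we have $|\cV|\le N^2/K^3$. Let $p_v$ be the probability of the label $v$, and let $\pi_v$ be the probability that two independent children with label $v$ cross. The children of a piece are disjoint, so two independent children cross with probability at most $k/N^2$. Hence $\sum_vp_v^2\pi_v\le k/N^2$.

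The labels outside $\cV$, together with those in $\cV$ that have $p_v\le1/(K|\cV|)$, have total probability at most $2/K$. Therefore
\[
\sum_vp_v\pi_v\le\frac2K+K|\cV|\frac{k}{N^2}\le\frac3K.
\]

(ii) In each $(q+\sigma)$-class, we choose one representative child for each $q$-label. If $D\le L/2$, then by (i) and \eqref{eq:close} we can do so in such a way that the random child is within distance $2^{-q}/K$ of its representative with probability at least $1-3/K$. If $D>L/2$, then $R\le2^{5D}$, and any choice works, since \eqref{eq:children} bounds the distance by $15RK2^{-q-\sigma}\le2^{-q}/K$.

So with probability at least $1-4/K$, the variable $Y^q$ equals its value on the representative. Given the class, the label has entropy $O(L+D)$. Also, $Y^q$ takes at most $2^{k^4}$ values. Hence $H(Y^q\mid X^{q+\sigma})\le O(L+D)+1+4k^4/K$.
\end{proof}

At an efficient level, the decoding lemma gains $G$ in resolution a constant fraction of the time.

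\begin{lemma}\label{lem:gain}
Suppose $D\le G$, $b\ge4L$, and $b+L+\sigma\le k^2$. Then
\[
\frac1L\sum_{q=b}^{b+L-1}H(Y^q)\le\frac1L\sum_{q=b}^{b+L-1}\Bigl(\frac18H(X^{q-G})+\frac78H(X^{q+\sigma})\Bigr)+O(GL).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:D}, $\log N\ge L-G/2\ge\ell+jl$, so we may draw probes and a target $\omega$ among the $N$ children, independently of $f$. Take $(f,W')$ to be the target. In this proof we condition all entropies on $\omega$ as well. This lowers $H(Y^q)$ by at most $\log N=O(L)$, and does not affect $H(X^{q-G})$ or $H(X^{q+\sigma})$.

Let $Z$ be the list of the $(b+L)$-labels of the children of $(f,W)$ at the $jl$ probes. We use this same $Z$ for all $q$. By Lemma~\ref{lem:labels},
\begin{equation}\label{eq:Z}
H(Z\mid X^{b-G})=O(jlL)=O(L^2).
\end{equation}

Fix $q$, and write $Y=Y^q$, $X^-=X^{q-G}$ and $X^+=X^{q+\sigma}$. Note that $X^+$ determines $X^-$. Let
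\[
\Delta(f)=-\log\Pr[X^+\mid X^-]
\]
be the information in the pattern $X^+$ of $f$, so that $\E\Delta=H(X^+\mid X^-)$.

In each $(q-G)$-class, apply Lemma~\ref{lem:decode} with the $q$-labels, and with the distribution on curves proportional to $1+\lfloor\Delta\rfloor$. Its hypothesis holds by Lemma~\ref{lem:labels}, because $30K2^{3G}N^2+2^{G+1}N\le2^{4G}N^2$ and $1/K\le\eta$. The resulting rule does not depend on the samples of the children.

Let $\mathcal E$ be the event that no output piece has the same value of $Y$ as the target. By \eqref{eq:close}, under the weighted distribution $\mathcal E$ has probability at most $1-\frac17(1-1/K)\le\frac78$. In terms of the uniform distribution, this gives
\begin{equation}\label{eq:tilt}
\E[\mathbf 1_{\mathcal E}\Delta]\le\tfrac78\,\E\bigl[1+\lfloor\Delta\rfloor\bigr]\le\tfrac78H(X^+\mid X^-)+1.
\end{equation}

Let $\xi$ record the $q$-label of the target, whether $\mathcal E$ occurs, and, if it does not, the index of an output piece with the correct value of $Y$. Then $H(\xi\mid X^-)=O(L)$. Outside $\mathcal E$, the triple $(X^-,Z,\xi)$ determines $Y$. On $\mathcal E$, we describe $Y$ by first describing $X^+$. Since entropy is at most cross-entropy,
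\[
H(Y\mid X^-,Z,\xi)\le\Pr[\mathcal E]\,H(X^+\mid X^-,\mathcal E)+H(Y\mid X^+)\le\E[\mathbf 1_{\mathcal E}\Delta]+H(Y\mid X^+).
\]
Writing $\mathbf I$ for mutual information, we also have
\[
\mathbf I(Y;Z\mid X^-)\le\mathbf I(X^+;Z\mid X^-)+H(Y\mid X^+).
\]
By Lemma~\ref{lem:base}(ii), $H(Y\mid X^+)=O(L)$. Combining these bounds with \eqref{eq:tilt},
\begin{align*}
H(Y)&\le H(X^-)+\mathbf I(Y;Z\mid X^-)+H(\xi\mid X^-)+H(Y\mid X^-,Z,\xi)\\
&\le\tfrac18H(X^-)+\tfrac78H(X^+)+\bigl(H(Z\mid X^{q-G})-H(Z\mid X^{q+\sigma})\bigr)+O(L).
\end{align*}

Now sum over $q$. The sequence $H(Z\mid X^i)$ is nonnegative and nonincreasing in $i$. So the differences in parentheses add up to at most $(G+\sigma)H(Z\mid X^{b-G})$, which is $O(GL^2)$ by \eqref{eq:Z}. Dividing by $L$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:small}
Let $b^*=4L+6G+\lceil JG/200\rceil$. For every $t_0$ with $J/2\le t_0\le J$, we have $h_{t_0}(b^*)=O(JGL)$.
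\end{lemma}

\begin{proof}
A uniform child of a uniform piece of level $t-1$ is a uniform piece of level $t$. We may therefore average Lemmas~\ref{lem:base}(ii) and~\ref{lem:gain} over $W$ and its sample. Samples that are not good contribute at most $(k+1)(k^2+1)/K\le1$. For $b\ge4L$ and $b+L+\sigma_t\le k^2$, we obtain
\begin{align}
\bar h_t(b)&\le\bar h_{t-1}(b+\sigma_t)+O(L+D_t),\label{eq:rec1}\\
\bar h_t(b)&\le\tfrac18\bar h_{t-1}(b-G)+\tfrac78\bar h_{t-1}(b+\sigma_t)+O(GL)\qquad\text{if }D_t\le G.\label{eq:rec2}
\end{align}

Define a random walk that starts at $b_{t_0}=b^*$ and runs through $t=t_0,\dots,1$ with independent steps. If $D_t>G$, put $b_{t-1}=b_t+\sigma_t$. If $D_t\le G$, put $b_{t-1}=b_t-G$ with probability $1/8$, and $b_{t-1}=b_t+\sigma_t$ otherwise. Let $\tau$ be the first level reached with $b_\tau<4L$, or $\tau=0$ if there is none. The walk never exceeds $b^*+JG/200$, so \eqref{eq:rec1} and \eqref{eq:rec2} apply at each step before $\tau$. Using \eqref{eq:efficient} to sum the error terms,
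\[
h_{t_0}(b^*)\le\bar h_{t_0}(b^*)\le\E\,\bar h_\tau(b_\tau)+O(JGL).
\]

By \eqref{eq:efficient}, at least $0.49J$ of the levels $1,\dots,t_0$ have $D_t\le G$. By Chernoff's bound, with probability $1-e^{-\Omega(J)}$ the unstopped walk takes at least $J/50$ downward steps. Its upward steps total at most $JG/200$, so in this case it falls below $4L$, and $\bar h_\tau(b_\tau)=O(kL)$. In every case $\bar h_\tau(b_\tau)=O(k^3)$. Since $J=k$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:proof}

We first turn the entropy bound into a subsystem with few columns.

\begin{lemma}\label{lem:step}
There is an absolute constant $c_1>0$ such that the following holds with $\eps_1=c_1/L$. Every $k$-system with $s,d\ge M$ has a subsystem whose parameters satisfy
\[
I'\ge I/\Gamma,\qquad s'\ge s/\Gamma,\qquad \Phi'\le\Gamma^{-\eps_1}\Phi
\]
for some $\Gamma$ with $2\le\Gamma\le M/2$.
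\end{lemma}

\begin{proof}
If at least $I/2$ incidences lie on curves with more than $4s$ incidences, then these curves give $I'\ge I/2$, $s'\ge4s$ and $\Phi'\le\Phi/16$. So we may assume that Lemma~\ref{lem:tower} applies.

Suppose we take the curves of some pieces in one window $W$ of level $t$, together with at most $\theta m_t$ columns that include all columns of $P_W$ incident with these curves. By Lemma~\ref{lem:tower}(c), this subsystem has $s'\ge s_t\ge s2^{-O(JL)}$ and
\begin{equation}\label{eq:Phi}
\Phi'\le\frac{\theta m_t}{s_t^2}\le2K^{6J}\theta\,\Phi\prod_{i\le t}\frac{N_i^2}{R_i}\le2^{JG/10^4}\,2^{-(D_1+\dots+D_t)}\,\theta\,\Phi.
\end{equation}
Put $D=D_1+\dots+D_J$. There are two cases.

\medskip
\noindent\emph{Case 1.} Suppose that $D\ge JG/2000$. There are at most $\prod_t5R_t=2^{O(JL+D)}$ windows of level $J$. Take the one with the most pieces, with all its pieces and columns. Then $I'\ge I2^{-O(JL+D)}$, and \eqref{eq:Phi} gives $\Phi'\le2^{-D/2}\Phi$. Since $D\ge J$, we can take $\Gamma=2^{CLD}$ for a large absolute constant $C$. This is bounded in terms of $k$, because $D_t\le JG+2\log(Kr)$ for all $t$.

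\medskip
\noindent\emph{Case 2.} Suppose that $D<JG/2000$, so Section~\ref{sec:entropy} applies. Choose $t\ge J/2+1$ with $D_t\le G$, and put $q=b^*-\sigma_t\ge4L+JG/200$. Group the pieces of level $t$ into \emph{cells}, according to the parent window, the pattern $X^{b^*}$ in the parent window, and the $q$-label.

Draw the samples and a uniformly random piece of level $t$. Given the samples, the parent window has entropy $O(JL+D)$, and the pattern adds $O(JGL)$ by Lemma~\ref{lem:small}. The label takes at most $5R_t(K2^q+1)=2^{O(JG)}$ values within a parent window. So the cell has entropy $O(JGL)$. By Markov's inequality, with probability at least $3/4$ it contains a $2^{-O(JGL)}$ fraction of all pieces of level $t$.

With probability at least $1-31/K$, the sample of the parent is good and two independent members of the cell cross with probability at most $1/10$. This follows from Lemma~\ref{lem:base}(i) and Markov's inequality. Fix a cell with both properties, and let $W'$ be its window. By Lemma~\ref{lem:tower}(c) there are at least $nK^{-3J}/4$ pieces of level $t$, so the cell has at least $100$ members.

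Three independent members of the cell are distinct and pairwise noncrossing with probability more than $1/2$. In that case they have the same order in every column of the span of $W'$. By symmetry, there are distinct noncrossing members $g$ and $g'$ such that at least $1/12$ of the members lie between them throughout the span. Take the curves of these members, and the columns of $P_{W'}$ incident with at least one of them. By Lemma~\ref{lem:tower}(c), $I'\ge I2^{-O(JGL)}$.

Let $x$ be one of the chosen columns. The curves incident with $x$ form an interval of $<_x$ containing a curve between $g$ and $g'$. So either both $g$ and $g'$ are incident with $x$, or a bounding cut of this interval separates them. The first alternative holds for at most $k$ columns. Each column of the second kind contributes at least $1/(6m_t)$ to $\delta_{W'}(g,g')$. By \eqref{eq:close}, the number of chosen columns is at most
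\[
k+6m_t2^{-q}/K\le2^{-JG/200}m_t,
\]
where we used that $m_t$ is large in terms of $k$. Now \eqref{eq:Phi} gives $\Phi'\le2^{-JG/400}\Phi$, and we can take $\Gamma=2^{CJGL}$ for a large absolute constant $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Consider first a $k$-system with $s,d\ge M$, where $k$ is large. Apply Lemma~\ref{lem:step} repeatedly, as long as both $s$ and $d$ are at least $M$. The number of columns never increases, so each step divides $d$, as well as $s$, by at most $\Gamma$. In particular, $d$ stays at least $2$. By \eqref{eq:CS}, $\Phi$ stays at least $1/(2k)$, so the process stops. When it does, the product of the factors $\Gamma$ is at least $\min(s,d)/M$. Hence the original system satisfies
\begin{equation}\label{eq:final}
\frac m{s^2}\ge\frac1{2k}\left(\frac{\min(s,d)}{M}\right)^{\eps_1},\qquad \eps_1=\Omega\!\left(\frac1{\sqrt k\log^5k}\right).
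\end{equation}

Now let $P$ and $\mathcal C$ be as in the theorem. List the points as $p_1,\dots,p_m$ in order of nondecreasing abscissa. Let $<_x$ order the curves by their heights on the vertical line through $p_x$. Curves that miss this line get height $+\infty$, and ties are broken by one fixed order. The curves through $p_x$ then form an interval. The relative order of two curves can change only at their at most $k$ common points and four endpoints, and at most twice at each. So we obtain a $k'$-system for every $k'\ge10k$. Take $k'$ to be the maximum of $10k$ and a large absolute constant. Then \eqref{eq:final} holds with $k'$ in place of $k$, and its exponent is at least $\eps=c'/(\sqrt k\log^5k)$ for a suitable absolute constant $c'$.

If $\min(s,d)<M$, then $I=O_k(m+n)$. Otherwise $s^2\min(s,d)^\eps=O_k(m)$. Substituting $s=I/n$ and $d=I/m$, we get
\[
I=O_k\bigl(m^{\frac{1+\eps}{2+\eps}}n^{\frac2{2+\eps}}\bigr)\quad\text{if }d\le s,\qquad I=O_k\bigl(m^{\frac1{2+\eps}}n\bigr)\quad\text{if }s\le d.
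\]
This proves Theorem~\ref{thm:general}. For $m=n$, the exponent is $\frac32-\frac{\eps}{4+2\eps}$, which proves Theorem~\ref{thm:main}.
\end{proof}

\section{Concluding remarks}

It would be interesting to remove the assumption of monotonicity. The proof of Lemma~\ref{lem:decode} uses only the separator theorem and the bound on crossings, and so adapts to arbitrary curves. The difficulty lies in Lemma~\ref{lem:labels}. A general curve can pass through a small window several times, and then two curves that enclose little area need not have nearby pieces.

We do not know whether $k^{-1/2+o(1)}$ is the true order of the saving. In our proof, the square root comes from spreading $k$ crossings over $l$ places with $l$ scales each. More places cost more information, while more scales use up the points on each curve faster. The exact exponent for a fixed $k\ge2$ is not determined here. Our method also says nothing about $k=1$, where the question of a polynomial improvement in Solymosi's theorem~\cite{So,SZ1} remains open.

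\end{document}
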